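\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\del}{\backslash}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\GF}{\mathrm{GF}}

\begin{document}
\title{The Perturbation Theorem for Binary Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \textit{patchwork} is a binary matroid built from a graph by attaching arbitrary pieces, each at no more than three vertices. We prove that a binary matroid with a large clique minor and no large projective geometry minor is a bounded-rank perturbation of a patchwork in which every piece contains only a bounded part of the clique. No connectivity is assumed. As an application, we show that in every proper minor-closed class of binary matroids, each member of sufficiently high vertical connectivity is a bounded-rank perturbation of a graphic or cographic matroid. This is the binary case of a statement announced by Geelen, Gerards, and Whittle and later shown to be false in odd characteristic. Our proof does not use their unpublished structure theory.
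\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}

Geelen, Gerards, and Whittle~\cite{ggw15} announced that the highly connected members of a minor-closed class of matroids over a finite field lie close to a few basic classes. Grace and van Zwam~\cite{gvz17} worked out what this would mean for binary matroids. We prove the binary perturbation theorem in the form in which it was announced, and we derive it from a structure theorem that has no connectivity hypothesis. Two definitions are needed.

A matroid $M$ is \textit{vertically $k$-connected} if its ground set has no partition into nonspanning sets $X$ and $Y$ with $r(X)+r(Y)-r(M)<k-1$. A binary matroid is a \textit{rank-$(\leq t)$ perturbation} of another if the two have binary representations whose difference has rank at most $t$.

\begin{theorem}\label{perturbation}
For every proper minor-closed class $\mathcal{M}$ of binary matroids, there exist $k,t\in\mathbb{Z}_+$ such that every vertically $k$-connected member of $\mathcal{M}$ is a rank-$(\leq t)$ perturbation of a graphic or a cographic matroid.
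\end{theorem}

A large clique minor decides which outcome occurs. The next result is the binary case of \cite[Theorem 3.3]{ggw15}, which is quoted as Theorem 1.1 in \cite{gvz17}.

\begin{theorem}\label{graphic}
For every $n\in\mathbb{Z}_+$, there exist $k,q,t\in\mathbb{Z}_+$ with the following property. Let $M$ be a binary matroid with an $M(K_q)$-minor and no $PG(n-1,2)$-minor. If $M$ or $M^*$ is vertically $k$-connected, then $M$ is a rank-$(\leq t)$ perturbation of a graphic matroid.
\end{theorem}

These statements were announced for all finite fields, with frame matroids in place of graphic matroids. Grace and van Zwam~\cite{gvz18} then found dyadic counterexamples and proposed weaker conjectures. Their examples leave the original statements open over $\GF(2)$. Applications such as those in \cite{gvz17} and \cite{nw} assume some version of the structure theory. The closest published result that we know of is due to Geelen and Nelson~\cite{gn17}, who treat matroids with a clique as a spanning restriction.

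Our main result describes a binary matroid around a large clique minor, whatever its connectivity. Informally, a \textit{patchwork} is a binary matroid divided into \textit{patches}, each of which communicates with the others only through at most three vertices of a graph; see Definition~\ref{patchwork}. For example, represent each edge $xy$ of a graph by the vector $x+y$. For a triangle $xyz$, introduce a new coordinate $w$ and the four vectors
\[
w+x,\qquad w+y,\qquad w+z,\qquad w+x+y+z.
\]
They form a patch that extends the triangle to a Fano matroid. We may do this at as many triangles as we like.

\begin{theorem}\label{main}
For every $n\in\mathbb{Z}_+$, there exist $q,t\in\mathbb{Z}_+$ with the following property. Let $M$ be a binary matroid with no $PG(n-1,2)$-minor, and let $K$ be a minor of $M$ that is the cycle matroid of a complete graph on at least $q$ vertices. Then $M$ is a rank-$(\leq t)$ perturbation of a patchwork on $E(M)$ in which each patch contains at most $t$ elements of $K$.
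\end{theorem}

The last condition says that the patches are small in the tangle determined by $K$. A local structure theorem of this kind is part of the program outlined in \cite{ggw13}; as far as we know, no proof has appeared. We do not treat tangles that control neither a large clique nor its dual, and we do not prove the refinement of Theorem~\ref{perturbation} in terms of templates.

The proof starts from a theorem of Seymour~\cite{s86} on triples of elements that lie in no common circuit. Geelen, Gerards, and Whittle~\cite{ggw26} recently extended that theorem to other fields for use in their structure theory, and we have adapted the terms \textit{coupled}, \textit{strand}, and \textit{patchwork} from their paper. Our argument has three steps.
\begin{enumerate}
\item Fix a set of elements, called roots. Show that either many independent circuits each contain three roots, or a bounded perturbation destroys all such circuits.
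\item Combine this with Seymour's theorem to treat matroids that have a subdivided clique as a restriction.
\item Show that a subdivided clique can be produced by contracting inside one side of a separation of bounded order.
\end{enumerate}

Section~\ref{Preliminaries} collects notation and known results. The three steps occupy Sections~\ref{Reducing}, \ref{Patchworks}, and~\ref{Clique Minors}. In Section~\ref{Highly Connected}, we deduce Theorems~\ref{perturbation} and~\ref{graphic}.

\section{Preliminaries}
\label{Preliminaries}

All matroids are binary and are regarded as finite families of vectors over $\GF(2)$. For $X\subseteq E(M)$, we write $\spn{X}$ for the span of $X$ and $\sigma(X)$ for its sum. Addition of sets means symmetric difference. A \textit{cycle} is a set with sum zero, and a \textit{cocycle} is a cycle of the dual. We write $\cZ(M)$ for the space of cycles and $\cZ(X)$ for $\cZ(M|X)$. If $\Pi$ is a subspace, then $M/\Pi$ is the matroid on $E(M)$ obtained by reducing every vector modulo $\Pi$. Other notation follows Oxley~\cite{o11}.

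Let $\lambda_M(X)=\dim(\spn{X}\cap\spn{E(M)-X})$. For disjoint sets $A$ and $B$, let $\kappa_M(A,B)$ be the least value of $\lambda_M(X)$ with $A\subseteq X\subseteq E(M)-B$. Both functions are invariant under duality and do not increase in minors. We use Tutte's Linking Theorem \cite[Theorem 8.5.2]{o11} in the following form: if $e\notin A\cup B$, then $\kappa(A,B)$ is preserved in at least one of $M\del e$ and $M/e$.

For matroids on a common ground set, put
\[
\dist(M,M')=\dim(\cZ(M)+\cZ(M'))-\dim(\cZ(M)\cap\cZ(M')).
\]
This is a metric, and it is invariant under duality. If $\dist(M,M')\leq t$, we say that $M'$ is \textit{within $t$} of $M$. In that case $M'$ is a rank-$(\leq t)$ perturbation of $M$, as one sees by extending a basis of the intersection of the two row spaces.

\begin{lemma}\label{distance}
\leavevmode
\begin{itemize}
\item[(i)] Deleting or contracting the same set in $M$ and $M'$ does not increase their distance. The ranks of a set in $M$ and $M'$ differ by at most $\dist(M,M')$, as do its values of $\lambda$.
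\item[(ii)] $M/\Pi$ is within $\dim\Pi$ of $M$.
\item[(iii)] Every minor of $M$ on $E(M)-X$ is within $\lambda_M(X)$ of both $M\del X$ and $M/X$.
\item[(iv)] $M$ is within $\lambda_M(X)$ of $(M|X)\oplus(M\del X)$, and within $2\lambda_M(X)$ of $(M|X)\oplus(M/X)$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to check (i) when one cycle space is a hyperplane of the other, and then it is immediate. Part (ii) is clear. For (iii), the cycle space of the minor lies between $\cZ(M\del X)$ and $\cZ(M/X)$, whose dimensions differ by $\lambda_M(X)$. For (iv), note that $\cZ(X)\oplus\cZ(M\del X)$ has codimension $\lambda_M(X)$ in $\cZ(M)$, and use (iii).
\end{proof}

A \textit{clique minor of order $q$} is a minor isomorphic to $M(K_q)$. A \textit{subdivided $K_d$} in $M$ is a restriction that is the cycle matroid of a subdivision of $K_d$. Its \textit{paths} are the $\binom d2$ sets that replace the edges of $K_d$.

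\begin{lemma}\label{sides}
Let $K$ be a clique minor of $M$. If $\lambda_M(X)\leq s$, then $X$ or $E(M)-X$ contains at most $s^2$ elements of $K$.
\end{lemma}

\begin{proof}
In any partition of the edges of a complete graph into two sets, one set is spanning. Here the other set has rank at most $s$, so it has at most $\binom{s+1}{2}$ edges.
\end{proof}

\begin{lemma}\label{clean}
For all $d$ and $t$, there is an integer $D(d,t)$ such that the following hold whenever $\dist(M,M')\leq t$.
\begin{itemize}
\item[(i)] If $M$ has a subdivided $K_{D(d,t)}$, then $M'$ has a subdivided $K_d$ in which each path is the union of two paths of the former.
\item[(ii)] If $M$ has a clique minor $K$ of order at least $D(d,t)$, then $M'$ has a clique minor of order $d$ on a subset of $E(K)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a linear map $\varphi$ from the subsets of $E(M)$ to $\GF(2)^t$ whose kernel meets $\cZ(M)$ in $\cZ(M)\cap\cZ(M')$. By Ramsey's theorem, we may assume that $\varphi$ is constant on the paths. Joining paths in pairs, we obtain a subdivision $H$ of $K_{d+t}$ with $\varphi=0$ on every path. Each cycle of $H$ is then a cycle of $M'$.

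To each cycle of $M'|E(H)$, assign its set of odd-degree vertices in $H$. These sets form a space of dimension at most $t$, so some set of at most $t$ vertices meets all the nonempty ones. We can remove those vertices by deleting $t$ branch vertices together with their paths. What remains has the same cycles in $M$ and $M'$. This proves (i). For (ii), apply (i) to $K$ and the corresponding minor of $M'$.
\end{proof}

We need two results about graphs. Let $\cB$ be a family of disjoint, connected, pairwise adjacent sets of vertices in a graph $G$; we call them \textit{branch sets}. For $U\subseteq V(G)$, consider the sets $Q$ of vertices such that some branch set avoids $Q$ and every path from $U$ to that branch set meets $Q$. Let $\rk(U)$ be the minimum of $\lfloor|\cB|/2\rfloor$ and the sizes of these sets $Q$. Call $U$ \textit{free} if $\rk(U)=|U|$. Robertson and Seymour proved the following; see \cite[(12.1)]{rs91} and \cite[(5.4)]{rs95}.

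\begin{theorem}\label{linkage}
The function $\rk$ is the rank function of a matroid. If a free set is partitioned into pairs, then there are vertex-disjoint paths joining the pairs.
\end{theorem}

The second result is Marx's bound on the number of important separators~\cite{m06}.

\begin{theorem}\label{important}
Let $v$ be a vertex of a graph, let $T$ be a set of vertices, and let $\rho\in\mathbb{Z}_+$. Among the connected sets of vertices that contain $v$, avoid $T$, and have at most $\rho$ neighbors, at most $4^{\rho^2}$ are maximal under inclusion.
\end{theorem}

\section{Reducing a Rooted Matroid}
\label{Reducing}

A \textit{rooted matroid} is a matroid $M$ with a distinguished set $S$ of elements, called \textit{roots}. The set $S$ need not be independent. The roots of a minor are the roots that remain in it. We call $M$ \textit{coupled} if no circuit contains three roots. Let $\df(M)$ be the least distance from $M$ to a coupled matroid with the same roots. Deleting or contracting a nonroot does not increase $\df(M)$.

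Let $M^+$ be obtained from $M$ by adding a nonroot element $s+s'$ for each pair of roots $s,s'$.

\begin{definition}
A \textit{tower of height $j$} is a matroid $N$ whose ground set has a partition into triples $T_1,\dots,T_j$ such that each $T_i$ is a circuit of $N/(T_1\cup\dots\cup T_{i-1})$. For a rooted matroid $M$, let $\mu(M)$ be the greatest height of a tower that is a minor of $M^+$ and consists of roots.
\end{definition}

The goal of this section is the following.

\begin{theorem}\label{rooted}
For every $j\geq0$, there is an integer $t$ such that every rooted matroid $M$ with $\mu(M)\leq j$ has $\df(M)\leq t$.
\end{theorem}

A tower $N$ of height $j$ is simple, has no coloops, and has rank $2j$. We regard it as a set of nonzero vectors in $\GF(2)^{2j}$, and we fix a basis $z_1,\dots,z_j$ of $\cZ(N)$. A \textit{witness} for $N$ in $M$ consists of a linear map $\tau\colon\spn{E(M)}\to\GF(2)^{2j}$ and cycles $f_1,\dots,f_j$ of $M$ such that, for each $i$,
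\begin{itemize}
\item $\tau$ vanishes on $f_i-S$, and
\item $z_i$ is the set of nonzero vectors $\alpha$ for which an odd number of roots $s\in f_i$ have $\tau(s)=\alpha$.
\end{itemize}

\begin{lemma}\label{witness}
We have $\mu(M)\geq j$ if and only if some tower of height $j$ has a witness in $M$.
\end{lemma}

\begin{proof}
Suppose that $N=M^+/C\del D$ is a tower on a set of roots, where $C\cup E(N)$ is spanning. Let $\tau$ be reduction modulo $\spn C$. Extend $z_i$ by elements of $C$ to a cycle of $M^+$. For each added element $s+s'$ in this cycle, add the cycle $\{s,s',s+s'\}$. The result is a cycle $f_i$ of $M$. Since $\tau(s)=\tau(s')$ at each such step, we have a witness.

Conversely, given a witness, contract all elements of $M^+$ on which $\tau$ vanishes. Roots with the same image become equal vectors. Each $\alpha\in E(N)$ is the image of some root $s_\alpha$, and $\{s_\alpha:\alpha\in z_i\}$ is a cycle of the contraction. The map $\tau$ shows that the roots $s_\alpha$ have no dependencies beyond those of $N$.
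\end{proof}

\begin{lemma}\label{basic}
Let $M$ be a rooted matroid.
\begin{itemize}
\item[(i)] $M$ is coupled if and only if $M^+$ is coupled, and this holds if and only if $\mu(M)=0$.
\item[(ii)] Taking minors does not increase $\mu$. Deleting a loop or coloop does not change $\mu$, nor does adding a nonroot in series or in parallel with a root.
\item[(iii)] $\mu(M)\geq\mu(M|F)+\mu(M/F)$ for every $F\subseteq E(M)$.
\end{itemize}
\end{lemma}

\begin{proof}
A rooted matroid is coupled exactly when no three roots form a $U_{2,3}$-minor. Suppose that $M$ is coupled, and let $N$ be any minor of $M$ on $S$. All circuits of $N$ have size at most two. So $N^+$ is the cycle matroid of a graph in which the roots share a vertex, and $N^+$ is coupled. This gives (i).

If $N$ is a minor of $M$, then $N^+$ is a minor of $M^+$. Loops and coloops are not needed in a witness. For a nonroot $e$, we have $\mu(M)=\max\{\mu(M\del e),\mu(M/e)\}$. If $e$ is in series or in parallel with a root, then one of these two operations undoes the extension and the other makes that root a coloop or a loop. This gives (ii).

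For (iii), take towers $N_1=(M|F)^+/C_1\del D_1$ and $N_2=(M/F)^+/C_2\del D_2$, where $C_1\cup E(N_1)$ spans $F$ and $C_2$ is independent modulo $\spn F$. Contract $C_1\cup C_2$ in $M^+$ and restrict to $E(N_1)\cup E(N_2)$. The result $N$ satisfies $N|E(N_1)=N_1$ and $N/E(N_1)=N_2$, so it is a tower.
\end{proof}

Put $c(j)=(j+1)4^j$ and $m(j)=2^{c(j)+1}$. The next lemma plays the part that the irrelevant vertex argument for clique minors plays in \cite{rs95}.

\begin{lemma}\label{essential}
Let $\mu(M)\geq j$. Let $Z$ be a set of nonroots such that each $e\in Z$ satisfies $\mu(M\del e)<j$ or $\mu(M/e)<j$. Then $\kappa_M(Z,S)\leq c(j)$.
\end{lemma}

\begin{proof}
Take a counterexample with $|E(M)|$ minimum. Choose a witness for a tower of height $j$ with $F=(f_1\cup\dots\cup f_j)-S$ minimal.

Let $e$ be a nonroot outside $F$, so that $\mu(M\del e)\geq j$. We claim that $\mu(M/e)<j$. If $e\in Z$, this is the hypothesis. If $e\notin Z$ and the claim fails, then Tutte's Linking Theorem shows that $M\del e$ or $M/e$ is a smaller counterexample.

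Let $\Omega$ be the span of the $j4^j$ vectors $\sigma(f_i\cap S\cap\tau^{-1}(\alpha))$. Suppose that a nonroot $e$ lies outside $\spn F+\Omega$. Choose a linear functional $\varphi$ that vanishes on $\spn F+\Omega$ and has $\varphi(e)=1$, and put
\[
\tau'(x)=\tau(x)+\varphi(x)\tau(e).
\]
An even number of the roots in $f_i\cap\tau^{-1}(\alpha)$ have $\varphi=1$, and $\tau'$ sends all of these to $\alpha+\tau(e)$. Hence $\tau'$ and the cycles $f_i$ form a witness. But $\tau'(e)=0$, so $\mu(M/e)\geq j$, contrary to the claim. Thus $\spn F+\Omega$ contains every nonroot. Since $\lambda_M(S)>c(j)$, it follows that $\dim(\spn F\cap\spn S)>4^j$.

For each vector in a basis of $\spn F\cap\spn S$, choose a cycle in $F\cup S$ whose intersection with $F$ sums to that vector. Some nonempty sum $y$ of these cycles has an even number of roots in each of the $4^j$ sets $\tau^{-1}(\alpha)$. There is an element $e\in y\cap F$. Adding $y$ to each $f_i$ that contains $e$ gives a witness with a smaller set $F$, a contradiction.
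\end{proof}

\begin{lemma}\label{switch}
Let $\mu(M)\geq j$. Let $I_1,\dots,I_{m(j)}$ be sets of nonroots, with union $I$, such that no element lies in more than two of them.
\begin{itemize}
\item[(i)] Suppose that $I$ is independent and that, for each $i$, every element of $I_i$ lies in a cycle contained in $I_i\cup S$. Then $\mu(M/I_i)\geq j$ for some $i$.
\item[(ii)] Suppose that $I$ is coindependent and that, for each $i$, every element of $I_i$ lies in a cocycle contained in $I_i\cup S$. Then $\mu(M\del I_i)\geq j$ for some $i$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $Z\subseteq I$ be minimal such that $N=M/(I-Z)$ has $\mu(N)\geq j$. By Lemma~\ref{essential}, the space $\spn Z\cap\spn S$ has dimension at most $c(j)$ in $N$. Since $Z$ is independent in $N$, fewer than $2^{c(j)}$ nonempty subsets of $Z$ have their sum in $\spn S$. Each $I_i$ that meets $Z$ contains such a subset, and each such subset lies in at most two of the sets $I_i$. So some $I_i$ avoids $Z$, as required. For (ii), delete instead of contracting, and do the counting in $N^*$.
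\end{proof}

We now give three ways to lower $\mu$ at a bounded cost in distance. Until the proof of Theorem~\ref{rooted}, let $\mu(M)=j\geq1$, let $m=m(j)$, and let $\ell=3m2^j$.

\begin{lemma}\label{long}
If some circuit of $M$ contains at least $\ell$ roots, then there is a rooted matroid $M_1$ with $\mu(M_1)<j$ and $\df(M)\leq\df(M_1)+1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{basic}(ii), we may first add a new nonroot in series with each root. Let $C$ be a circuit with at least $\ell$ roots, and let $e_0\in C-S$. Then $S\cup(C-e_0)$ is independent; extend it to a basis $B$. For $s\in C\cap S$, let $g_s$ be the fundamental cocircuit of $s$ with respect to $B$. It contains $e_0$.

For $R\subseteq C\cap S$, put $M_R=M/((B-R)\cup e_0)$, so that $R$ is a circuit of $M_R$. An element $e\notin B$ partitions $R$ according to whether $e\in g_s$. Suppose that both parts have size at least three, and call them $R_0$ and $R_1$, with $|R_0|\geq|R_1|$. Then $R_1\cup e$ is a circuit of $M_R$, and contracting it gives $M_{R_0}$ up to a loop. By Lemma~\ref{basic}, we have $\mu(M_{R_0})<\mu(M_R)$. Starting with $R=C\cap S$, we can therefore replace $R$ by $R_0$ at most $j$ times. We obtain a set $R$ with $|R|\geq3m$ such that each $e\notin B$ lies in at most two, or in all but at most two, of the sets $g_s$ with $s\in R$.

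Let $H$ be the set of elements $e\notin B$ of the second kind. Let $M_1$ be the matroid whose cocycle space is generated by $H$ and the cocycles of $M$. It is within $1$ of $M$. For $s\in R$, put $D_s=(g_s+H)-s$. Then $D_s$ avoids $B\cup e_0$, the set $D_s\cup s$ is a cocycle of $M_1$, and no element lies in more than two of the sets $D_s$. The only nonempty cocycle of $M_1$ avoiding $B$ is $H$, which contains $e_0$. So the union of the sets $D_s$ is coindependent in $M_1$.

Let $T\subseteq R$ be a triple, let $D=\bigcup_{s\in T}D_s$, and let $F=E(M)-(D\cup T)$. In $M\del D$, the elements of $T$ are in series and lie in the circuit $C$. So $(M\del D)/F$ is a triangle, and $\mu(M|F)<j$. On the other hand, $M_1|F=M|F$, because $H\cap F=g_s\cap F$ for $s\in T$. The elements of $T$ are coloops of $M_1\del D$. Hence $\mu(M_1\del D)<j$. Applying Lemma~\ref{switch}(ii) to $m$ disjoint triples, we conclude that $\mu(M_1)<j$.
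\end{proof}

An \textit{obstruction} is a union $Y$ of circuits such that every circuit contained in $Y$ has at least three roots.

\begin{lemma}\label{sunflower}
There is an integer $k$, depending only on $j$, with the following property. If some obstruction in $M$ has more than $k$ roots, then there is a rooted matroid $M_1$ with $\mu(M_1)<j$ and $\df(M)\leq\df(M_1)+1$.
\end{lemma}

\begin{proof}
Let $Y$ be the obstruction. By Lemma~\ref{long}, we may assume that each of its circuits has fewer than $\ell$ roots. We may also add a nonroot in parallel with each root. Extend $Y-S$ to a basis $B$ of $Y$. Let $z_1,z_2,\dots$ be the fundamental circuits in $Y$, with $z_i-B=\{u_i\}\subseteq S$. They cover $Y$, so there are more than $k/\ell$ of them.

For $k$ large, the sunflower lemma~\cite{er60} gives more than $2^{j+1}m$ indices for which the sets $z_i\cap S$ pairwise intersect in a common set $S_0$. Call the sets $(z_i\cap S)-S_0$ \textit{petals}. At most one petal is a singleton, since $z_i+z_{i'}$ has at least three roots. Discard it, and let $R$ be the remaining set of indices. If $S_0$ were empty, then contracting $Y-S$ would turn the petals into mutually skew circuits of size at least three, giving $\mu(M)>j$. So $S_0\neq\emptyset$.

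For $R'\subseteq R$, let $Y(R')$ be the union of the sets $z_i+z_{i'}$ with $i,i'\in R'$. An element $e$ partitions $R$ according to whether $e\in z_i$. Suppose that both parts have size at least two. Let $R_0$ be the larger part, and take distinct $i,i'$ in the other. Put $F=Y(R_0)$ and $F'=F\cup(z_i+z_{i'})$. A cycle in $F'$ is a sum of fundamental circuits indexed by $R_0\cup\{i,i'\}$. It avoids both $S_0$ and $e$, so it uses an even number of indices from each part. Therefore $(M|F')/F$ is a circuit. This circuit contains two petals, so $\mu(M|Y(R_0))<\mu(M|Y(R))$. After replacing $R$ by $R_0$ at most $j$ times, we have $|R|\geq2m$, and each element lies in at most one, or in all but at most one, of the circuits $z_i$ with $i\in R$.

Let $H$ be the set of elements of the second kind, so that $S_0\subseteq H\subseteq B$. Put $M_1=M/\spn{\sigma(H)}$. The sets $Q_i=z_i+H$, for $i\in R$, are disjoint cycles of $M_1$. The union of the sets $Q_i-u_i$ lies in $B-S_0$, so it is independent in $M_1$. Obtain $I_i$ from $Q_i-u_i$ by replacing each root with its parallel copy. For distinct $i,i'\in R$, the matroid $M_1/(I_i\cup I_{i'})$ equals $M/(Q_i\cup Q_{i'})$ up to loops, because $\sigma(Q_i)=\sigma(H)$. The set $Q_i\cup Q_{i'}=z_i+z_{i'}$ contains a circuit with at least three roots. Hence $\mu(M_1/(I_i\cup I_{i'}))<j$. Applying Lemma~\ref{switch}(i) to $m$ disjoint pairs, we conclude that $\mu(M_1)<j$.
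\end{proof}

It remains to treat the case where all obstructions have at most $k$ roots.

\begin{definition}
Let $Y$ be an obstruction with as many roots as possible. A \textit{link at} a root $a\in Y$ is a cycle $y$ with $y\cap S=\{a,u\}$ for some $u\notin Y$. We call $u$ the \textit{outer root}, $y\cap Y$ the \textit{foot}, and $y-Y$ the \textit{stem} of $y$. A \textit{spray} is a pair $(Y,\cL)$, where $Y$ is as above and $\cL$ is a set of links with distinct outer roots, such that $\cZ(Y)$ and $\cL$ generate the cycle space of the \textit{union} $Y\cup\bigcup\cL$.
\end{definition}

If links are omitted from a spray, the result is a spray, since the omitted outer roots no longer belong to the union.

\begin{lemma}\label{links}
Let $(Y,\cL)$ be a spray with union $W$.
\begin{itemize}
\item[(i)] If $y\in\cL$ is a link at $a$, then each element of its foot lies in exactly the same members of $\cZ(Y)$ as $a$.
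\item[(ii)] Links in $\cL$ at different roots are disjoint.
\item[(iii)] Two links in $\cL$ at the same root have nested feet. If their feet are distinct, then their stems are disjoint.
\item[(iv)] Let $W'\supseteq W$ with $\dim\cZ(W')=\dim\cZ(W)+1$, and suppose that the cycles in $\cZ(W')-\cZ(W)$ contain a root outside $W$. Then one such cycle $y$ either is disjoint from $W$ or is a link for which $(Y,\cL\cup\{y\})$ is a spray.
\end{itemize}
\end{lemma}

\begin{proof}
We repeatedly use the following consequence of the choice of $Y$. If all nonempty cycles of a set have at least three roots, then together they cover no more roots than $Y$ does. For $z\in\cZ(Y)$, let $z_e$ be $1$ if $e\in z$ and $0$ otherwise. Note that adding distinct members of $\cL$ to $z$ never lowers its number of roots.

For (i), let $e\neq a$ be in the foot of $y$. The cycles of $(Y\cup y)-e$ are the sets $z+z_ey$ with $z\in\cZ(Y)$. They cover the outer root of $y$ and all roots of $Y$ other than $a$. So they avoid $a$, which means that $z_e=z_a$ for all $z$.

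For (ii), suppose that $e\in y\cap y'$, where $y$ and $y'$ are links at different roots. The cycles of $(Y\cup y\cup y')-e$ are generated by $y+y'$ and the sets $z+z_ey$. The nonempty ones have at least three roots. They cover $Y\cap S$ and two outer roots, a contradiction.

If (iii) fails for links $y$ and $y'$ at $a$, then, after exchanging them if necessary, we can choose
\[
e'\in(y'-y)\cap Y\qquad\text{and}\qquad e\in((y-y')\cap Y)\cup((y\cap y')-Y).
\]
By (i), the cycles of $(Y\cup y\cup y')-\{e,e'\}$ are the sets $z+z_a(y+y')$. Again they cover $Y\cap S$ and two outer roots, a contradiction.

For (iv), choose $y\in\cZ(W')-\cZ(W)$ avoiding the outer roots of $\cL$. Then $\cZ(Y\cup y)$ is generated by $\cZ(Y)$ and $y$. The set $Y\cup y$ has too many roots to be an obstruction. So, after adding a member of $\cZ(Y)$, we may assume that $y$ has at most two roots. If one is in $Y$, then $y$ is the required link. Otherwise all roots of $y$ lie outside $W$. If there is an element $e\in y\cap Y$, then the cycles $z+z_ey$ of $(Y\cup y)-e$ cover too many roots. Suppose that some $e\in y$ lies in the stem of a link $y'\in\cL$. The cycles of $(Y\cup y\cup y')-e$ are generated by $\cZ(Y)$ and $y+y'$. The nonempty ones have at least three roots, and again they cover too many. So $y\cap W=\emptyset$.
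\end{proof}

Call a spray \textit{tidy} if there are at most $m$ links at each root of $Y$ and these have distinct feet. A root $a\in Y$ is \textit{full} if there are exactly $m$ links at $a$. Let $L_a$ be the smallest foot at $a$ if $a$ is full, and let $L_a=\{a\}$ otherwise. The sets $L_a$ are disjoint. The \textit{center} of the spray is $J=Y-\bigcup_aL_a$. Note that $J$ contains no roots, and that each foot at $a$ lies in $L_a\cup J$.

\begin{lemma}\label{center}
If every obstruction has at most $k$ roots, then some tidy spray has a center $J$ with $\kappa_M(J,S)\leq k(m+1)$.
\end{lemma}

\begin{proof}
Choose a tidy spray with $|J|$ minimum and, subject to this, with as many links as possible. Consider all choices of a tidy spray $(Y,\cL)$ with this center and this number of links, together with disjoint sets $C,D\subseteq E(M)-(J\cup S)$, such that the union $W$ of the spray satisfies
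\[
W\cap D=\emptyset,\qquad\cZ(W\cup C)=\cZ(W),\qquad\kappa_{M/C\del D}(J,S)=\kappa_M(J,S).
\]
The set $C$ is allowed to meet $W$. Make the choice with $|C\cup D|$ maximum and, subject to this, with $|W-(C\cup S)|$ minimum. Put $N=M/C\del D$. Every nonroot of $N$ lies in $\cl_M(W\cup C)$, since otherwise Tutte's Linking Theorem would allow us to add it to $C$ or to $D$.

Let $S_1$ be a basis of $S-W$ in $M/(C\cup(W\cap S))$. If $S_1$ is independent in $M/(C\cup W)$, then $r(N)=r_N(W-C)+|S_1|$, and so
\[
\kappa_M(J,S)\leq\lambda_N(S)\leq r_N(S)-|S_1|\leq|W\cap S|\leq k(m+1).
\]
Suppose instead that $S_1$ contains a circuit $S_2$ of $M/(C\cup W)$. Then Lemma~\ref{links}(iv) applies to $W'=W\cup C\cup S_2$. By the choice of $S_1$, no member of $\cZ(W')-\cZ(W)$ is contained in $C\cup S$. So we obtain a link $y\subseteq W'$, at a root $a$ say, such that $(Y,\cL\cup\{y\})$ is a spray. Let $B$ be its foot. We apply Lemma~\ref{links} to this larger spray in each of three cases.

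First, suppose that some $y'\in\cL$ has foot $B$. Replace $y'$ by $y$. The cycle $y+y'$ has an element outside $C\cup S$. This element belongs to $W-Y$ and to no other link, so it lies in $y'-y$. Thus $W-(C\cup S)$ becomes smaller.

Second, suppose that $a$ is full and $B\subsetneq L_a$. Replace $Y$ by $Y+y$, whose cycles are the sets $z+z_ay$ with $z\in\cZ(Y)$, and replace each link $y'$ at $a$ by $y'+y$. This gives a tidy spray with the same center, in which the outer root of $y$ has taken the place of $a$. Its union is $(W-B)\cup(y-Y)$. The stem $y-Y$ avoids $W$, so it lies in $C\cup S$. Therefore $B\not\subseteq C\cup S$, and again $W-(C\cup S)$ becomes smaller.

In both cases, the new union together with $C$ lies in $W'$ and omits a root of $W$. Its cycle space thus has dimension at most $\dim\cZ(W)$, and so it is generated by the new spray. Hence the displayed conditions still hold, and we have a contradiction.

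In the remaining case, $B$ is a new foot, and $B\supsetneq L_a$ if $a$ is full. If $a$ is not full, then adding $y$ gives more links without enlarging the center. If $a$ is full, then replacing the link with foot $L_a$ by $y$ gives a smaller center. Either outcome contradicts our first choice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rooted}]
We use induction on $j$. The case $j=0$ is Lemma~\ref{basic}(i). Let $\mu(M)=j\geq1$. By Lemma~\ref{sunflower}, we may assume that every obstruction has at most $k$ roots. Take the spray $(Y,\cL)$ and center $J$ given by Lemma~\ref{center}. Since $M$ is not coupled, $Y\neq\emptyset$. Let $\Pi$ be the span of the vectors $\sigma(L_a)$, and put $M_1=(M/\Pi)/J$. We show that $\mu(M_1)<j$.

Number the links at each full root $a$ as $y_{a,1},\dots,y_{a,m}$. Their stems are cycles of $M_1$. Let $I_i$ be the set of nonroots in the stems of the links $y_{a,i}$, as $a$ ranges over the full roots. The sets $I_i$ are disjoint. Their union is independent modulo $\spn Y$, and hence is independent in $M_1$.

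Let $F_i$ consist of $J$, the roots of $Y$ that are not full, and the stems of the links $y_{a,i}$. Then $\spn{F_i}=\Pi+\spn{J\cup I_i}$, so $M_1/I_i$ equals $M/F_i$ up to loops. By Lemma~\ref{links}(i), the cycles of $F_i$ are the sets
\[
z+\sum_{a\text{ full}}z_ay_{a,i}\qquad(z\in\cZ(Y)).
\]
Hence $F_i$ contains a circuit with at least three roots, and $\mu(M_1/I_i)<j$ for every $i$. By Lemma~\ref{switch}(i), we have $\mu(M_1)<j$.

Finally, choose $X$ with $J\subseteq X\subseteq E(M)-S$ and $\lambda_M(X)\leq k(m+1)$. By Lemma~\ref{distance},
\begin{align*}
\df(M)&\leq\df(M/X)+2k(m+1)\\
&\leq\df(M/J)+2k(m+1)\\
&\leq\df(M_1)+k+2k(m+1).
\end{align*}
The result follows by induction.
\end{proof}

\section{Patchworks}
\label{Patchworks}

\begin{definition}\label{patchwork}
Let $M$ be represented in a vector space that contains, as a subspace, the space $\Gamma$ of even subsets of a finite set $V$ of \textit{vertices}. The \textit{patches} are the components of $M/\Gamma$. The \textit{attachments} of a patch $P$ are the vertices that occur in members of $\spn P\cap\Gamma$. We call $M$ a \textit{patchwork} if each patch has at most three attachments.
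\end{definition}

An element in $\Gamma$ is a patch by itself, so it is a loop or an edge $x+y$. Each cycle meets each patch in a set whose sum lies in $\Gamma$. In particular, a union $X$ of $p$ patches has $\lambda_M(X)\leq2p$. The direct sum of a patchwork with any matroid is a patchwork.

\begin{lemma}\label{patchfacts}
Let $M$ be a patchwork.
\begin{itemize}
\item[(i)] Every minor of $M$ is a patchwork, each of whose patches lies in a patch of $M$.
\item[(ii)] If an independent set $B_P$ is chosen in each patch $P$, then the restriction of $M$ to the union of these sets is graphic.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), deletion is clear. Contracting an element outside $\Gamma$ leaves $\Gamma$ intact, and contracting an edge $x+y$ identifies $x$ with $y$. In neither case does a patch gain attachments.

For (ii), each member of $\spn{B_P}\cap\Gamma$ is the sum of a unique subset of $B_P$. If the only nonzero member is $x+y$, draw that subset as a path from $x$ to $y$. Suppose that the nonzero members are $x+y$, $y+z$, and $x+z$. The corresponding subsets have the form $L_x\cup L_y$, $L_y\cup L_z$, and $L_x\cup L_z$, where $L_x$, $L_y$, and $L_z$ are disjoint and at most one is empty. Draw these three sets as paths from a common vertex to $x$, $y$, and $z$. The resulting graph has the same cycles as the restriction, and the elements not drawn are coloops.
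\end{proof}

Given any subspace $\Gamma$ and a nonzero vector $v\in\Gamma$, a \textit{strand for $v$} is an independent set $X$ with $\sigma(X)=v$ and $\spn X\cap\Gamma=\{0,v\}$.

\begin{lemma}\label{strand}
Let $\Gamma$ be a subspace, and let $P$ be a component of $M/\Gamma$ with $\dim(\spn P\cap\Gamma)\leq2$. Then $P$ contains a strand for every nonzero vector in $\spn P\cap\Gamma$.
\end{lemma}

\begin{proof}
This is clear in dimension at most one. Otherwise, write the given vector as $u+v$, where $\{u,v\}$ is a basis of $\spn P\cap\Gamma$. Consider the matroid on $P\cup\{u,v\}$. Neither $u$ nor $v$ is a coloop, and contracting both leaves a connected matroid. So $u$ and $v$ lie in the same component, and hence in a common circuit. The rest of that circuit is a strand for $u+v$.
\end{proof}

We quote Seymour's theorem~\cite{s86} in the form given in \cite[Theorem 2.1]{ggw26}.

\begin{theorem}\label{triples}
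If three distinct elements of a vertically $4$-connected binary matroid $M$ are independent and lie in no common circuit, then $M$ is graphic.
\end{theorem}

The reduction along small separations in the next proof is outlined in \cite{ggw26}.

\begin{lemma}\label{coupled}
A coupled matroid $M$ with $r(S)\geq4$ is a patchwork in which $S\subseteq\Gamma$.
\end{lemma}

\begin{proof}
We use induction on the rank. By Lemma~\ref{basic}(i), we may replace $M$ by $M^+$. The roots and their pairwise sums then form a clique, up to loops and parallel elements. If $M$ is vertically $4$-connected, then it is graphic by Theorem~\ref{triples}, and we are done.

Otherwise, there is a partition into nonspanning sets with $\lambda\leq2$. One side, say $A_0$, spans the clique. Let $B$ be a component of $M/\cl(A_0)$, let $A=E(M)-B$, and let $\Pi=\spn A\cap\spn B$. Then $\dim\Pi\leq2$, the set $A$ is nonspanning, and $M/A$ is connected. Obtain $M_1$ from $M|A$ by adding the nonzero vectors of $\Pi$. By Lemma~\ref{strand}, each subspace of $\Pi$ has the form $\spn{B'}\cap\spn A$ with $B'\subseteq B$. So every minor of $M_1$ on a set of roots is a minor of $M$, and $M_1$ is coupled. By induction, $M_1$ is a patchwork with $S\subseteq\Gamma$. We may assume that its ambient space meets $\spn{E(M)}$ in $\spn A$.

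If $\Pi\subseteq\Gamma$, then the added elements, if any, form an edge or a triangle. We add $B$ as a new patch. Otherwise some added element lies outside $\Gamma$, in a patch $P$ say. If $\dim\Pi=2$, then a second added element lies in $P$, because the three form a cycle. So $\Pi\subseteq\spn P$, and adding $B$ to $P$ creates no new attachments. In either case, deleting the added elements gives the result.
\end{proof}

\begin{proposition}\label{subdivided}
For every $n$, there exist $d_0,t_0\in\mathbb{Z}_+$ with the following property. Let $M$ have no $PG(n-1,2)$-minor, and let $M$ contain a subdivided $K_d$ with $d\geq d_0$. Then $M$ is within $t_0$ of a patchwork in which each patch meets at most $2^{t_0+2}$ paths of the subdivided $K_d$.
\end{proposition}

\begin{proof}
Fix a branch vertex $o$. For each path $Q$ at $o$, add the vector $\sigma(Q)$ as a root. Call the resulting rooted matroid $\widehat M$. The sum of every path lies in $\spn S$. We make the following observation.
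\begin{itemize}
\item[($*$)] A set $X$ of nonroots meets at most $2^{\lambda(X)}$ paths.
\end{itemize}
Indeed, the vectors $\sigma(Q\cap X)$, for the paths $Q$ that meet $X$, are distinct and lie in the spans of both $X$ and its complement. The same is true after contracting a proper subset of each path.

Put $j=n+2^n$ and $c=c(j)$. It suffices to show that $\mu(\widehat M)<j$. For then, by Theorem~\ref{rooted}, the matroid $\widehat M$ is within $t_0$ of a coupled matroid, where $t_0$ depends only on $n$. If $d\geq t_0+5$, then that matroid is a patchwork with $S\subseteq\Gamma$, by Lemma~\ref{coupled}. Each patch $P$ other than a root avoids $S$ and has $\lambda_{\widehat M}(P)\leq t_0+2$. We apply ($*$) and delete $S$.

Suppose that $\mu(\widehat M)\geq j$. Reserve one element of each path. Contract a maximal set of the other elements of the paths subject to keeping $\mu\geq j$, and call the result $N$. By Lemma~\ref{essential} and ($*$), all but at most $2^c$ paths have become single elements. Let $G$ be the corresponding spanning subgraph of $K_d$. Choose a minimal set $Y\subseteq E(N)-S$ with $\mu(N|(Y\cup S))\geq j$, and let $\Pi=\spn Y\cap\spn S$ in $N$. By Lemma~\ref{essential}, we have $\dim\Pi\leq c$. We regard $\Pi$ as a space of even subsets of $V(K_d)$. Then $M(K_d)/\Pi$ has a tower of height $j$ as a minor, on a set of edges at $o$. Also, $M(G)/\Pi$ is a minor of $M$, up to loops.

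We first find $PG(n-1,2)$ in $M(K_d)/\Pi$. Give each vertex $v$ the vector of the edge $ov$, and give $o$ the vector $0$. Contracting an edge identifies the vectors of its ends. Perform the contractions that produce the tower, and write $T_i=\{a_i,b_i,c_i\}$. The vectors $a_i$ and $b_i$ are all independent, and $c_i=a_i+b_i+w_i$, where $w_i$ is spanned by the earlier triples. For $i\leq n$, identify $b_i$ with $0$. Put $U=\spn{a_1,\dots,a_n}$.

Now take $i=n+1,\dots,j$ in turn. Let $\Lambda\subseteq U$ consist of $0$ and the current vectors of the earlier triples. If $\Lambda\neq U$, then $\Lambda$ is not closed under addition, so there are more than $|\Lambda|$ sums $x+y$ with $x,y\in\Lambda$. Choose one with $x+y+w_i\notin\Lambda$, and identify $a_i$ with $x$ and $b_i$ with $y$. This preserves the dimension of $U$ and enlarges $\Lambda$. Eventually $\Lambda=U$.

Thus there is a partition of $V(K_d)$, with $2^n$ distinguished parts, such that contracting the edges inside the parts leaves a $PG(n-1,2)$-restriction on the edges between distinguished parts. The matroid on those edges is determined by the parities, on the distinguished parts, of the members of $\Pi$ that are even on every other part. Some $c$ or fewer of the other parts already impose all of these evenness conditions. We merge the rest into a distinguished part, leaving at most $2^n+c$ parts.

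All but at most $2^{c+1}$ vertices of $G$ are adjacent to every other vertex. For $d_0$ large, some part contains $2(2^n+c)$ such vertices that lie in exactly the same members of $\Pi$. Move two of them into each other part. No parities change, and now the parts are connected and pairwise adjacent in $G$. Hence $M(G)/\Pi$ has a $PG(n-1,2)$-minor, a contradiction.
\end{proof}

\section{Clique Minors}
\label{Clique Minors}

A matroid with a large clique minor need not contain a subdivided $K_5$, as cubic graphs show. In a patchwork, however, a subdivided clique appears after contracting inside a small separation. It is essential below that $R$ does not depend on $s$. The way we use Theorem~\ref{linkage} to build a subdivision is familiar from the work of Grohe and Marx~\cite{gm15}.

\begin{lemma}\label{hubs}
For every $d\geq3$, there is an integer $R=R(d)$ such that, for every $s$, the following holds when $q$ is sufficiently large. Let $M$ be a patchwork with a clique minor $K$ of order at least $q$, and suppose that each patch contains at most $s$ elements of $K$. Let $A\subseteq E(M)$ satisfy $\lambda_M(A)\leq s$ and $|A\cap E(K)|\leq s$. Then there are sets $X\subseteq\overline X\subseteq E(M)-A$ such that:
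\begin{itemize}
\item[(i)] $\lambda_M(\overline X)\leq R$ and $|\overline X\cap E(K)|\leq R^2$;
\item[(ii)] $X$ is independent in $M/(E(M)-\overline X)$;
\item[(iii)] $M\del A/X$ has a clique minor $K^\circ$ of order at least $s$ with $E(K^\circ)\subseteq E(K)$, and it has a subdivided $K_d$ in which every path meets $E(K^\circ)$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $h=8d^2$, $\rho=dh^2+h$, and $R=3\rho$.

\smallskip
\textit{The graph.} Contract a maximal subset of $A$ that is independent modulo $\spn{E(M)-A}$, and delete all but a basis $B$ of the rest of $A$. The result is a patchwork $M_1$ with $M_1\del B=M\del A$. The set $B$ spans $\spn A\cap\spn{E(M)-A}$ and has size at most $s$. For each subset of $E(M)-A$, the intersection of its span with the span of its complement is the same in $M_1$ as in $M$. So we may check (ii) and the bound on $\lambda$ in $M_1$. From now on, patches are patches of $M_1$.

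Let $A'$ be the union of $A$ and the patches that meet $B$, and let $V_0$ be the set of attachments of these patches. Then $|V_0|\leq3s$, $\lambda_M(A')\leq2s$, and $|A'\cap E(K)|\leq s+s^2$. As $q$ grows, a random subclique of $K$ of any fixed order avoids $A'$ and has at most one element in each patch, with probability tending to $1$. By Lemmas~\ref{distance}(iii) and~\ref{clean}, the matroid $M\del A'$ therefore has a clique minor $K'$ on a subset of $E(K)$, of order as large as we wish, with at most one element in each patch.

Let $C$ be an independent set whose contraction produces $K'$. In each patch $P$ outside $A'$, choose a basis containing $P\cap(C\cup E(K'))$. Draw these bases as in the proof of Lemma~\ref{patchfacts}(ii), but represent each of the paths drawn by a single edge, which \textit{carries} the elements of that path. This gives a graph $H$ that includes all vertices of the patchwork. A patch with attachments appears in $H$ as an edge, as a claw with a new central vertex, or as a path $xyz$. In the last case, add a \textit{chord} $xz$ carrying a strand for $x+z$, which exists by Lemma~\ref{strand}. We reserve the word \textit{triangle} for the three edges of such a patch. Let $G$ be the graph $H$ together with the chords.

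The matroid $K'$ is a minor of the cycle matroid of a subdivision of $H$. So $H$ has branch sets, one for each vertex of $K'$, any two of which are joined by an edge carrying the corresponding element of $K'$. Choose disjoint pairs of branch sets covering about half of them. Call the edges that join these pairs \textit{matching edges}, and call their ends \textit{terminals}.

\smallskip
\textit{The hubs.} A \textit{fan} from a set $U$ of nonterminals is a family of paths in $G$ from $U$ to distinct terminals that meet $U$ only in their first vertices and are disjoint outside $U$. Call a nonterminal \textit{high} if it has a fan of size $h$. If there are $d$ high vertices, take them as \textit{hubs}, and put $X=\overline X=\emptyset$.

Suppose that there are fewer than $d$ high vertices. A set of nonterminals with at most $\rho$ neighbors contains no whole branch set, so it meets at most $\rho$ branch sets. By Theorem~\ref{important}, we can therefore choose a branch set $U_0$ that has no terminal and no high vertex, and that avoids every connected set of nonterminals that meets $V_0$ and has at most $\rho$ neighbors.

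The set $U_0$ has a fan to all the terminals. Let $U\subseteq U_0$ be a minimal connected set with a fan of size $dh^2$. By considering a vertex $v$ for which $U-v$ is connected, we see that every fan from $U$ has size less than $\rho$. By Menger's theorem, some set $Q$ of at most $\rho$ vertices outside $U$ meets every path from $U$ to a terminal. Let $\overline U$ be the component of $G-Q$ that contains $U$. It contains no terminal and, by the choice of $U_0$, no vertex of $V_0$.

Attach a fan of size $dh^2$ to a spanning tree of $U$, and prune the result until all its leaves are terminals. This tree has maximum degree less than $h$, since $U$ has no high vertex. Root it in $U$, and repeatedly remove a minimal subtree of descendants that contains at least $h$ of the original leaves. Each such subtree contains fewer than $h^2$ of them, so we can do this $d$ times. The intersections of these subtrees with $U$ are disjoint trees. We take them as the hubs. Each has a fan of size $h$ that avoids the others.

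Let $X$ be a basis of the set of elements carried by the edges of the hubs. Let $\overline X$ be the union of the patches whose edge, claw, or triangle meets $\overline U$. No patch outside $\overline X$ has an attachment in $\overline U$, whereas each member of $\spn X\cap\Gamma$ is a subset of $U$. This gives (ii). A common attachment of a patch in $\overline X$ and a patch outside it either lies in $Q$ or is adjacent to the center of a claw, with that center in $Q$. Hence $\lambda(\overline X)\leq3\rho=R$. Likewise, at most $2\rho$ matching edges belong to patches in $\overline X$. So Lemma~\ref{sides} gives (i).

\smallskip
\textit{The subdivision.} In both cases, at most $d$ branch sets meet the hubs. Let $\cB$ consist of the others, and let $K^\circ$ be the corresponding subclique of $K'$. The elements carried by the edges of $H$ that avoid the hubs are skew to $X$. So $K^\circ$ is a minor of $M\del A/X$.

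Choose $2d^2$ matching edges between members of $\cB$, and call them \textit{special}. Discard the chords in their patches, which then no longer count as triangles. Each such chord has a terminal as an end, so it is not an edge of a hub. Let $G^\circ$ be obtained from $G$ by deleting these chords and the vertices of the hubs, and define $\rk$ with respect to $G^\circ$ and $\cB$.

From the fan of size $h$ at each hub, discard the paths that meet another hub, end outside the members of $\cB$, or use a discarded chord. At least $4d^2$ paths remain. Keep $2d^2$ of them, no two with their first edges in the same triangle. Their second vertices form a set with $\rk\geq d^2$. Indeed, a set of fewer than $d^2$ vertices misses one of these paths together with the branch set in which it ends.

By Theorem~\ref{linkage}, we can greedily choose $d-1$ of these second vertices for each hub so that all the chosen vertices are distinct and form a free set. The ends of the special edges lie in distinct branch sets, so they also form a free set. By augmentation, we can add both ends of $\binom d2$ special edges to the chosen vertices and keep the set free. Theorem~\ref{linkage} now gives a path between each two hubs, through a special edge, such that these paths are disjoint outside the hubs.

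No two of the paths use the same triangle, by the choice of first edges. If one path uses two edges of a triangle, replace them with the third. A triangle can still contain both an edge of a hub and an edge of a path. In that case, its patch has only two attachments after $X$ is contracted, and we replace the set carried by the edge of the path with a minimal subset that has the same sum modulo $\spn X$. Each triangle now contributes at most one strand to the paths, and the other patches are represented exactly by $H$. Hence the elements carried by the paths form a subdivided $K_d$ in $M\del A/X$. Each path contains the element of $K^\circ$ carried by its special edge. This proves (iii).
\end{proof}

We will now prove Theorem~\ref{main}, which we restate in terms of distance. The induction follows the pattern of iterative compression~\cite{rsv04}: a slightly too large perturbation is used to find a small one.

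\begin{theorem}\label{maindist}
For every $n$, there exist $q,t\in\mathbb{Z}_+$ with the following property. If $M$ has no $PG(n-1,2)$-minor and has a clique minor $K$ of order at least $q$, then $M$ is within $t$ of a patchwork in which each patch contains at most $(t+2)^2$ elements of $K$.
\end{theorem}

\begin{proof}
Take $d_0$ and $t_0$ from Proposition~\ref{subdivided}. For each integer $u\geq0$, choose $d_u'\geq d_0$ with
\[
\binom{d_u'}{2}>2^{t_0+2}+(u+t_0+2)^2,
\]
and put $D_u=D(d_u',u)$ and $R_u=R(D_u)$, using Lemmas~\ref{clean} and~\ref{hubs}. Set
\[
t=t_0+2(R_{t_0}+t_0)\qquad\text{and}\qquad p=t+1.
\]
We use Lemma~\ref{hubs} in two rounds. The value of $s$ for the second round is chosen large in terms of the constants above. Then the value of $s$ for the first round is chosen, and finally $q$. None of these choices affects $t$.

We use induction on $|E(M)|$. If $M=K$, the result is clear. Otherwise, remove an element $e$ so as to keep $K$ as a minor, apply induction, and restore $e$ as a coloop if it was deleted or as a loop if it was contracted. This gives a patchwork $M_0$ within $p$ of $M$, each of whose patches contains at most $(t+2)^2$ elements of $K$. By Lemma~\ref{clean}, it has a large clique minor $K_0$ on a subset of $E(K)$.

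\smallskip
\textit{First round.} For $i=1,\dots,p+1$, apply Lemma~\ref{hubs} to $M_0$ and $K_0$, with $d=D_p$ and $A=\overline X_1\cup\dots\cup\overline X_{i-1}$, to obtain sets $X_i\subseteq\overline X_i$. Put $Y=E(M)-\bigcup_i\overline X_i$. By part (ii) of that lemma, the union of the disjoint sets $X_i$ is independent in $M_0/Y$. So it has nullity at most $p$ in $M/Y$, and some $X_i$ is independent in $M/Y$. Fix this $i$. Then
\begin{equation}\label{skew}
(M/X_i)|Y=M|Y,\quad\text{and}\quad\lambda_{M/X_i}(Y')=\lambda_M(Y')\text{ for all }Y'\subseteq Y.
\end{equation}

Let $K_0^\circ$ be the clique minor of $M_0/X_i$ given by Lemma~\ref{hubs}(iii). By Lemma~\ref{clean}, the matroid $M/X_i$ has a subdivided $K_{d_p'}$ in which each path meets $E(K_0^\circ)$. Proposition~\ref{subdivided} gives a patchwork $M_1$ within $t_0$ of $M/X_i$. Each patch of $M_1$ has $\lambda\leq p+t_0+2$ in $M_0/X_i$ and, by the choice of $d_p'$, misses more than $(p+t_0+2)^2$ elements of $K_0^\circ$. By Lemma~\ref{sides}, it contains at most $(p+t_0+2)^2$ of them. By Lemma~\ref{clean}, the patchwork $M_1$ has a large clique minor $K_1$ on a subset of $E(K_0^\circ)$.

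\smallskip
\textit{Second round.} The set $A=E(M_1)-Y$ has $\lambda_{M_1}(A)\leq(p+1)R_p+p+t_0$, and it contains at most $(p+1)R_p^2$ elements of $K_1$. Apply Lemma~\ref{hubs} to $M_1$, $K_1$, and $A$, with $d=D_{t_0}$. We obtain sets $X\subseteq\overline X\subseteq Y$ and a large clique minor $K_1^\circ$ of $M_1/X$. By \eqref{skew}, we have $\lambda_M(\overline X)\leq R_{t_0}+t_0$.

Also by \eqref{skew}, the matroid $(M|Y)/X$ is within $t_0$ of $(M_1|Y)/X$. So Lemma~\ref{clean} shows that $M/X$ has a subdivided $K_{d_{t_0}'}$ in which each path meets $E(K_1^\circ)$. Proposition~\ref{subdivided} gives a patchwork $M_2$ within $t_0$ of $M/X$. For each patch $P$ of $M_2$, we have $\lambda_{M_1/X}(P-X_i)\leq2t_0+2$. As before, it follows that $P$ contains at most $(2t_0+2)^2$ elements of $K_1^\circ$.

Now put
\[
M'=(M|\overline X)\oplus(M_2/(\overline X-X)).
\]
This is a patchwork, and by Lemma~\ref{distance} it is within $t_0+2\lambda_M(\overline X)\leq t$ of $M$. Each of its patches lies in $\overline X$ or in a patch of $M_2$. Since $K_1^\circ$ is large, each patch misses more than $(t+2)^2$ elements of $K_1^\circ$, and hence of $K$. Each patch also has $\lambda_M\leq t+2$. Lemma~\ref{sides} completes the proof.
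\end{proof}

\section{Highly Connected Matroids}
\label{Highly Connected}

High connectivity leaves room for only boundedly many nongraphic patches. When it is $M^*$ that is highly connected, the proof of this depends on Lemma~\ref{patchfacts}(ii), which uses the fact that the field is $\GF(2)$.

\begin{proof}[Proof of Theorem~\ref{graphic}]
Take $q$ and $t$ from Theorem~\ref{maindist}, and put $k=3t+4$. Let $K$ be the clique minor, and let $M'$ be the patchwork given by that theorem. We show that, if $q$ is sufficiently large, then $M$ is within $6t$ of a graphic matroid.

Let $X$ be a union of at most $t+1$ patches. Then $\lambda_M(X)\leq3t+2<k-1$, and $X$ contains at most $(t+1)(t+2)^2$ elements of $K$. For $q$ large, the rank and the nullity of $K\del X$ both exceed $3t+2$. By Lemma~\ref{distance}(iii), the matroid $M/X$ has positive rank and $M\del X$ has positive nullity. That is, $X$ spans neither $M$ nor $M^*$.

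Suppose that $M$ is vertically $k$-connected. Then each such $X$ is coindependent in $M$, so it has nullity at most $t$ in $(M')^*$. Thus at most $t$ patches contain a cocircuit of $M'$. Let $X_0$ be their union. Then $r_{M'}(X_0)\leq\lambda_{M'}(X_0)+t\leq3t$. Every other patch is spanned by its complement, and so lies in $\Gamma$. Hence $M'\del X_0$ is graphic.

Suppose instead that $M^*$ is vertically $k$-connected. Then each such $X$ is independent in $M$, so it has nullity at most $t$ in $M'$. Thus at most $t$ patches contain a circuit of $M'$, and their union $X_0$ has nullity at most $t$. By Lemma~\ref{patchfacts}(ii), the matroid $M'\del X_0$ is again graphic.

In either case, $M'$ is within $2t$ of $(M'|X_0)\oplus(M'\del X_0)$, and $M'|X_0$ is within $3t$ of a matroid consisting only of loops or only of coloops. The result follows.
\end{proof}

To find the clique minor, we use the binary case of a theorem of Davies, Hatzel, Knauer, McCarty, and Ueckerdt~\cite{dhkmu}.

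\begin{theorem}\label{girth}
For every $q$, there is an integer $g$ such that every nonempty cosimple binary matroid with no circuit of size less than $g$ has an $M(K_q)$-minor or an $M^*(K_q)$-minor.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{perturbation}]
Every binary matroid is a minor of a binary projective geometry. So we can choose $n$ such that no member of $\mathcal{M}$, and no dual of a member, has a $PG(n-1,2)$-minor. Take $k$, $q$, and $t$ from Theorem~\ref{graphic}, whose proof bounds the distance by $t$. Increase $k$ so that it is at least the integer $g$ of Theorem~\ref{girth}.

Let $M\in\mathcal{M}$ be vertically $k$-connected. Adding the same loops and parallel elements to two matroids preserves their distance, and these operations preserve being graphic and being cographic. So we may assume that $M$ is simple. If $r(M)\leq k$, then $M$ is within $k$ of a matroid consisting of loops. Otherwise, $M$ has no cocircuit of size less than $k$, since such a cocircuit and its complement would violate vertical $k$-connectivity. By Theorem~\ref{girth} applied to $M^*$, either $M$ or $M^*$ has an $M(K_q)$-minor. Applying Theorem~\ref{graphic} to that matroid, we conclude that $M$ is within $t$ of a graphic or a cographic matroid.
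\end{proof}

\end{document}
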